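# Schramm–Loewner networks on Riemann surfaces: large deviations and the geodesic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abuzaid, Healey, and Peltola [AHP26] proved a large deviation principle (LDP) as $\kappa\to0$ for multiradial $\mathrm{SLE}_\kappa$, a random star in the disk with one interior vertex. We prove an LDP for $\mathrm{SLE}_\kappa$ *networks*. These are random embeddings of a finite graph, with any number of interior vertices of any degrees, in a given isotopy class on a compact Riemann surface. The topology is that of uniform convergence of the edges, and the good rate function is explicit in terms of Loewner energies and the Brownian loop measure. The main step is to grow the network outward from its vertices, which bounds its law by a product measure and makes escape estimates unnecessary. As a corollary, if every edge separates two simply connected faces, the network converges to the unique one whose edges are hyperbolic geodesics and do not spiral.

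## 1 Introduction

The starting point of this article is the large deviation principle (LDP) of [AHP24, AHP26] for multiradial Schramm–Loewner evolution as $\kappa\to0+$. Multiradial $\mathrm{SLE}_\kappa$ is a random star: $n$ curves join the boundary of the disk to one interior vertex. That vertex makes the interaction of the curves infinite, so the rate function has to be renormalized. We prove the LDP with the star replaced by a general finite graph, and the disk by a general compact Riemann surface (Theorem 1.2). We also compute the rate function (Theorem 1.3) and study its zeros (Theorem 1.4).

Informally, we find a functional $\mathcal I\ge0$ on embedded graphs such that
$$
\mathsf P^\kappa[\text{the network is close to }\Gamma]\approx\exp\big(-\mathcal I(\Gamma)/\kappa\big),\qquad\kappa\to0+ .
$$
Such statements are known for one curve [Wan19, AP25], for multichords [PW24], for $\mathrm{SLE}_\kappa(\rho)$ [Kru24], and for multiradial and half-watermelon SLE [AHP24, AHP26, CHW26]. In these results the curves lie in a simply connected domain and start on its boundary. Curves with a common endpoint are followed toward it, and an explicit driving process is used to bound the probability of a late escape.

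This method is not available for a general graph. An edge between two interior vertices has no end on the boundary, and its law involves partition functions that are not known in closed form. We therefore reverse the direction of growth. Near each vertex we grow a small star outward, driven by a stationary Dyson Brownian motion, and we join these stars by chords sampled in a universal cover. The distant past of each star is deterministically small, so no escape estimate is needed.

### 1.1 Setup and the LDP

Let $X$ be a compact connected Riemann surface, possibly with boundary. A *network* in $X$ is a finite embedded graph $\Gamma$ with labelled edges such that:

- each edge is a simple curve joining two different vertices;
- edges meet each other and $\partial X$ only at vertices;
- vertices on $\partial X$ have degree one, and each interior vertex $v$ has degree $n_v\ge1$.

Write $V$ for the set of vertices and $V^\circ$ for the interior ones. We exclude the case where $X$ is the sphere and $|V|=2$. Fix an isotopy class $\mathcal N$ of networks relative to $V$. The distance between two networks is the largest uniform distance, modulo reparameterization, between corresponding edges.

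The *faces* of $\Gamma$ are the components of its complement in the interior of $X$. An edge $e$ is *dividing* if it separates two different faces, both simply connected. The union $\Omega_e$ of $e$ and these two faces is then a simply connected domain.

To define the random network, remove a closed Jordan disk around each $v\in V^\circ$ and mark $n_v$ points on its boundary. On the remaining surface, multiple $\mathrm{SLE}_\kappa$ is defined by conformal restriction [KL07, Law11, JL18]; see Section 2.2. Keep the configurations *of type $\mathcal N$*, that is, those giving an element of $\mathcal N$ when the disks are collapsed, and normalize.

**Proposition 1.1.** *Fix $\kappa\in(0,2]$. As the disks shrink, these laws converge weakly to a probability measure $\mathsf P^\kappa$ on $\mathcal N$, which does not depend on the disks or on the marked points. Moreover:*

*(a) given the other edges, a dividing edge $e$ is a chordal $\mathrm{SLE}_\kappa$ in $\Omega_e$;*

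*(b) for the star with $n$ edges in $\overline{\mathbb D}$ centered at $0$, the measure $\mathsf P^\kappa$ is the $n$-radial $\mathrm{SLE}_\kappa$ of [HL21].*

We call $\mathsf P^\kappa$ the *$\mathrm{SLE}_\kappa$ network* in the class $\mathcal N$. Our main result is the following.

**Theorem 1.2.** *The family $(\mathsf P^\kappa)$ satisfies an LDP on $\mathcal N$ with a good rate function $\mathcal I$: for every open $O\subset\mathcal N$ and closed $A\subset\mathcal N$,*
$$
\liminf_{\kappa\to0+}\kappa\log\mathsf P^\kappa[O]\ge-\inf_O\mathcal I,\qquad
\limsup_{\kappa\to0+}\kappa\log\mathsf P^\kappa[A]\le-\inf_A\mathcal I .
$$

For the star and for chords in the disk, this recovers the LDPs of [AHP26] and [PW24] for unparameterized curves. It also covers trees, planar maps with fixed vertices, loops through prescribed points, and chords in multiply connected domains. We do not treat spiraling or boundary vertices of higher degree, for which see [CHW26].

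### 1.2 The Loewner energy of a network

Let $\mathcal T_n=\{\theta\in\mathbb R^n:\theta^1<\dots<\theta^n<\theta^1+2\pi\}$ and
$$
\mathcal U(\theta)=-2\sum_{i<j}\log\sin\frac{\theta^j-\theta^i}2 .
$$
For an absolutely continuous $\theta\colon(-\infty,0]\to\mathcal T_n$, put
$$
E(\theta)=3\,\mathcal U(\theta_0)+\frac12\int_{-\infty}^0\big|\dot\theta_s-2\nabla\mathcal U(\theta_s)\big|^2\,ds ,\tag{1.1}
$$
and put $E(\theta)=\infty$ otherwise. The integral term is the Dyson–Dirichlet energy [AHP26] of the time reversal of $\theta$.

Fix a small $r>0$ and a local coordinate at each interior vertex. A *decomposition* of $\Gamma$ cuts it into *stubs* $K_v$ and *chords* $\eta_e$. The stub $K_v$ consists of initial pieces of the edges at $v$, of joint logarithmic capacity $r$, generated by a driving function $\theta^v$ on $(-\infty,0]$. The chords are the remaining parts of the edges.

Let $\xi_e$ be a lift of $\eta_e$ to the universal cover of $X\setminus\bigcup_vK_v$. Let $I(\xi_e)$ be its chordal Loewner energy, and $H_e$ the Poisson kernel of the cover between its endpoints. Define
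$$
\mathcal F=\sum_{v\in V^\circ}E(\theta^v)+\sum_e\big(I(\xi_e)-3\log H_e\big)+12\big(\mathcal L(\eta)+\Lambda(K)\big),\tag{1.2}
$$
where $\mathcal L$ and $\Lambda$ are the finite Brownian loop terms (2.1) and (2.11).

**Theorem 1.3.** *For any $r<1/100$, we have*
$$
\mathcal I(\Gamma)=\min\{\mathcal F:\text{decompositions of }\Gamma\}-\min\mathcal F ,
$$
*where $\min\emptyset=\infty$. If $e$ is dividing, there is a functional $\mathcal I_e$ of the other edges such that*
$$
\mathcal I(\Gamma)=\mathcal I_e(\Gamma\setminus e)+I_{\Omega_e}(e),\tag{1.3}
$$
*where $I_{\Omega_e}$ is the chordal Loewner energy in $\Omega_e$.*

Thus the renormalization at a vertex is entirely contained in the one-vertex functional $E$. Call a dividing edge $e$ *geodesic* if it is a hyperbolic geodesic of $\Omega_e$.

**Theorem 1.4.** *Suppose that all edges are dividing. Then $\mathcal I$ has exactly one zero $\Gamma_0$. It is the only network in $\mathcal N$ whose edges are geodesic and have tangents at the interior vertices. In particular, $\mathsf P^\kappa$ converges to the point mass at $\Gamma_0$, and the complement of any neighborhood of $\Gamma_0$ has probability at most $e^{-a/\kappa}$ for some $a>0$ and all small $\kappa$.*

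The uniformizing maps of the faces of $\Gamma_0$ continue one another across the edges, up to real Möbius maps. Hence $\Gamma_0\cup\partial X$ is the real locus of a projective structure with real monodromy. For a cycle on the sphere, $\Gamma_0$ is the piecewise geodesic curve of Bonk, Junnila, Rohde, and Wang [BJRW24]. They proved its uniqueness by potential theory, and they interpreted it heuristically as an $\mathrm{SLE}_{0+}$ loop through the given points.

Several ideas below are borrowed. Outward growth with a normalized loop term appears for one curve in [FL13], and the universal cover is used for annulus SLE in [Law11]. The use of the mixing of Dyson Brownian motion comes from [HL21]. Lemma 4.1 follows Azencott's quasi-continuity method [Aze80], and Lemma 4.3 is modelled on the uniqueness of harmonic maps into trees [GS92].

Section 2 contains the preliminaries. We prove Proposition 1.1 in Section 3 and the theorems in Section 4.

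## 2 Chords, stubs, and holes

In this section we describe the two building blocks of a network and show that the terms in (1.2) depend continuously on them. Results quoted from the literature are labelled by letters. Throughout, $\kappa\in(0,2]$, so that
$$
\mathfrak b=\frac{6-\kappa}{2\kappa}\ge1,\qquad\mathfrak c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}<0 .
$$
We also write $\tilde{\mathfrak b}=\mathfrak b(\kappa-2)/4$.

### 2.1 Brownian loop measure

Let $\mu_\Omega$ be the Brownian loop measure [LW04] on a Riemann surface $\Omega$. It is conformally invariant and consistent under restriction. Its contractible loops are the projections of the loops in the universal cover. We abbreviate
$$
\mu_\Omega[A;T]=\mu_\Omega[\ell\text{ meets }A\text{ and }\ell\not\subset T].
$$
We use three standard facts on a fixed compact surface; compare [PW24, Lemma 3.2].

**(L1)** The loops of diameter at least $\delta$ that avoid a given continuum of diameter at least $\delta$ have mass at most $C(\delta)$. The contribution of loops of long duration is uniformly small. If the surface has boundary, the continuum may be omitted.

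**(L2)** If continua $A_m$ converge in the Hausdorff metric to a nondegenerate continuum $A$, then $\mathbf 1\{\ell\text{ meets }A_m\}\to\mathbf 1\{\ell\text{ meets }A\}$ for almost every $\ell$.

**(L3)** If two nondegenerate continua share an interior point of the surface, then the loops in any neighborhood of that point which meet both have infinite mass.

### 2.2 Multiple SLE on bordered surfaces

Let $T$ be simply connected, with marked prime ends $x,y$. Write $\mathrm{SLE}_T$ for the law of chordal $\mathrm{SLE}_\kappa$ from $x$ to $y$. Write $H_T$ for the boundary Poisson kernel, normalized by $H_{\mathbb H}=(x-y)^{-2}$. It depends on boundary coordinates at $x$ and $y$.

**Lemma A** ([Zha08, LSW03, SW05, Law09]). *(i) The law $\mathrm{SLE}_T$ is reversible.*

*(ii) If $T'\subset T$ is simply connected and agrees with $T$ near $x$ and $y$, then*
$$
H_{T'}^{\mathfrak b}\,\mathrm{SLE}_{T'}(d\eta)=\mathbf 1\{\eta\subset T'\}\,e^{\frac{\mathfrak c}2\mu_T[\eta;T']}\,H_T^{\mathfrak b}\,\mathrm{SLE}_T(d\eta).
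$$

*(iii) For an initial segment $\alpha$ up to a stopping time, put $\nu_T(d\alpha)=(H_T/H_{T\setminus\alpha})^{\mathfrak b}\,\mathrm{SLE}_T(d\alpha)$, where $H_{T\setminus\alpha}$ is taken between the tip and $y$. While $\alpha$ stays away from $y$, this measure does not depend on $y$. On segments having a neighborhood in $T'$, we have $\nu_{T'}=e^{\frac{\mathfrak c}2\mu_T[\alpha;T']}\nu_T$. Finally, $\nu_{\mathbb D}$ is $e^{-\tilde{\mathfrak b}t}$ times the law of radial $\mathrm{SLE}_\kappa$, where $t$ is the capacity of $\alpha$ and the coordinate at the tip is the angle after mapping out.*

Now let $\Omega$ be the interior of a compact bordered surface, with distinct marked boundary points $x_e,y_e$ and boundary coordinates at them. Choose a homotopy class of paths from $x_e$ to $y_e$ for each $e$. Let $\pi_e\colon\mathbb H\to\Omega$ be the universal covering map that sends $0,\infty$ to $x_e,y_e$, sends the imaginary axis to a path in this class, and satisfies $|\pi_e'(0)|=1$.

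Let $H_e$ be the Poisson kernel of the cover between $0$ and $\infty$, in the given coordinates. Summing Green's functions over the deck group shows that the sum of $H_e$ over all classes is the Poisson kernel $H_\Omega(x_e,y_e)$.

Given simple chords $\xi_e$ in $(\mathbb H;0,\infty)$, put $\eta_e=\pi_e(\xi_e)$. If the $\eta_e$ are simple and disjoint, define
$$
\mathcal L(\eta)=\int\big(N(\ell)-\mathbf 1\{\ell\text{ meets }\eta\}\big)\,d\mu_\Omega(\ell).\tag{2.1}
$$
Here $N(\ell)$ is the number of lifted chords met by a lift of $\ell$ if $\ell$ is contractible, and $N(\ell)=0$ otherwise. In all other cases put $\mathcal L(\eta)=+\infty$. *Multiple SLE* on $\Omega$ is the measure
$$
Q_\Omega=\sum_{\text{classes}}e^{\frac{\mathfrak c}2\mathcal L(\eta)}\prod_eH_e^{\mathfrak b}\,\mathrm{SLE}_{\mathbb H}(d\xi_e),\tag{2.2}
$$
viewed as a measure on $\eta=(\eta_e)$. In the disk, this is the measure of [KL07].

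A *tube* for $e$ is a Jordan domain $T_e\subset\Omega$ bounded by two arcs of $\partial\Omega$, around $x_e$ and $y_e$, and two disjoint crosscuts, called its sides. Countably many systems of disjoint tubes cover all configurations.

**Lemma 2.1.** *Let $T=\bigcup_eT_e$ be a union of disjoint tubes, and let $\tilde T_e$ be the lift of $T_e$ containing $\xi_e$. On the event that $\eta_e\subset T_e$ for all $e$,*
$$
\mathcal L(\eta)=\sum_e\mu_{\mathbb H}[\xi_e;\tilde T_e]-\mu_\Omega[\eta;T],\tag{2.3}
$$
$$
Q_\Omega(d\eta)=e^{-\frac{\mathfrak c}2\mu_\Omega[\eta;T]}\prod_eH_{T_e}^{\mathfrak b}\,\mathrm{SLE}_{T_e}(d\eta_e).\tag{2.4}
$$

*Proof.* Loops contained in $T$ contribute zero to (2.1). For any other loop, $N(\ell)$ is the sum over $e$ of the number of its closed lifts under $\pi_e$ that meet $\xi_e$. Every such lift leaves $\tilde T_e$, and (2.3) follows by unfolding. Inserting (2.3) into (2.2) and applying Lemma A(ii) gives (2.4). ∎

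Let $\alpha=(\alpha_j)$ be disjoint initial segments of some of the chords, stopped at a stopping time of the joint filtration. We will only use the common time of Section 2.3, which is such a stopping time [HL21, Section 3]. Take disjoint simply connected $T_j\subset\Omega$ containing neighborhoods of the $\alpha_j$, and set
$$
\nu_\Omega(d\alpha)=e^{-\frac{\mathfrak c}2\mu_\Omega[\alpha;T]}\prod_j\nu_{T_j}(d\alpha_j),\qquad T=\bigcup_jT_j .
$$
By Lemma A(iii), this does not depend on the $T_j$. If $\Omega'\subset\Omega$ contains a neighborhood of $\alpha$, it follows that
$$
\nu_{\Omega'}(d\alpha)=e^{\frac{\mathfrak c}2\mu_\Omega[\alpha;\Omega']}\,\nu_\Omega(d\alpha).\tag{2.5}
$$
Let $\eta'$ denote what remains of $\eta$ after $\alpha$. Then $\mu_\Omega[\eta;T]=\mu_\Omega[\alpha;T]+\mu_{\Omega\setminus\alpha}[\eta';T]$ for any system of tubes. Hence (2.4) and the domain Markov property in each tube give
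$$
Q_\Omega(d\eta)=\nu_\Omega(d\alpha)\,Q_{\Omega\setminus\alpha}(d\eta').\tag{2.6}
$$
The coordinates at the tips cancel in this product. By Lemma A(i), the orientations of the chords are immaterial.

### 2.3 Multiradial Loewner evolution and stubs

In the common parameterization, $n$-radial $\mathrm{SLE}_\kappa$ is the Loewner chain
$$
\partial_tg_t=g_t\sum_j\frac{e^{\mathrm i\theta^j_t}+g_t}{e^{\mathrm i\theta^j_t}-g_t}
$$
driven by Dyson Brownian motion,
$$
d\theta_t=-2\nabla\mathcal U(\theta_t)\,dt+\sqrt\kappa\,dB_t .\tag{2.7}
$$
Put $\mathcal Z=e^{-\mathcal U/\kappa}$. Modulo the simultaneous shift of all angles by $2\pi$, the process (2.7) is reversible, with invariant density proportional to $\mathcal Z^4$.

**Lemma B** ([HL21], in the form of [HPW25, Section 1.2]). *Up to common time $t$, the law $P$ of $n$-radial $\mathrm{SLE}_\kappa$ has density*
$$
e^{at}\,e^{\frac{\mathfrak c}2\mathcal L-\tilde{\mathfrak b}\sum_jt_j}\,\prod_j(h_j')^{\mathfrak b}\;\frac{\mathcal Z(\theta_t)}{\mathcal Z(\theta_0)}
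$$
*with respect to independent radial $\mathrm{SLE}_\kappa$ curves. Here $a=a(n,\kappa)$ is a constant, $\mathcal L$ is (2.1) in $\mathbb D$, and $t_j$ is the capacity of the $j$-th curve. The factor $h_j'$ is the derivative, at the tip, of the transition from the mapping-out function of that curve to $g_t$.*

By Lemma A(iii), with tip coordinates given by $g_t$, this reads
$$
P(d\alpha)=e^{at}\,\frac{\mathcal Z(\theta_t)}{\mathcal Z(\theta_0)}\,\nu_{\mathbb D}(d\alpha).\tag{2.8}
$$

**Lemma C** ([HL21, Section 5]). *Modulo the shift, the ratio of the transition density of (2.7) to the invariant density tends to one as $t\to\infty$, uniformly in both arguments.*

A *marked hull* of radius $\rho$ is a pair $(f,\theta)$ with $\theta\in\mathcal T_n$. The map $f$ is continuous on $\{|z|\ge1\}$, it is conformal and omits $0$ on $\{|z|>1\}$, and $f(z)=\rho z+O(1)$ at infinity. The hull itself is $K=\mathbb C\setminus f(\{|z|>1\})$. Its marked prime ends are the $f(e^{\mathrm i\theta^j})$, and its boundary coordinate is $\arg f^{-1}$. Koebe's theorem and the maximum principle give
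$$
K\subset\{|z|\le4\rho\},\qquad|f(z)-\rho z|\le5\rho .\tag{2.9}
$$
By inversion, the Loewner chain can be run from any marked hull toward $\infty$. In time $t$ it multiplies the radius by $e^{nt}$.

Call $\theta\colon(-\infty,0]\to\mathcal T_n$ *regular* if it generates disjoint simple curves on each compact time interval. Paths of (2.7) are almost surely regular [HL21], and so are paths of locally finite energy [AHP24].

For a regular $\theta$, let $\gamma^\tau(s)$, $-\tau\le s\le0$, be the curves that it generates from the disk of radius $e^{-n\tau}$. If $\sigma>\tau$, then $\gamma^\sigma(s)$ is the image of $e^{n\tau}\gamma^\tau(s)$ under the map $f$ of a hull of radius $e^{-n\tau}$. Hence, by (2.9), for each of the $n$ curves,
$$
|\gamma^\sigma(s)-\gamma^\tau(s)|\le5e^{-n\tau}\quad(-\tau\le s\le0),\qquad|\gamma^\sigma(s)|\le4e^{ns}.\tag{2.10}
$$
So $\gamma=\lim_{\sigma\to\infty}\gamma^\sigma$ exists and obeys the same bounds. It consists of $n$ simple curves that meet only at $\gamma(-\infty)=0$. We call $r\gamma$ the *stub* of radius $r$ driven by $\theta$. It is a marked hull with angles $\theta_0$.

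If stubs converge uniformly to a stub, they are uniformly locally connected. Their maps $f$ then converge uniformly [Pom92, Corollary 2.4].

### 2.4 Topological lemmas for surfaces with holes

For each $v\in V^\circ$, fix a coordinate disk $B_v=\{|z_v|<1\}$ centered at $v$. We take their closures to be disjoint from each other and from $\partial X$. Fix $r<1/100$.

Let $K=(K_v)$ be marked hulls of radii at most $r$, placed in these coordinates, and put $\Omega_K=X\setminus\bigcup_vK_v$. Say that a loop *crosses at $v$* if it meets both circles $|z_v|=1/2$ and $|z_v|=1$. Define
$$
\Lambda(K)=\mu_{\Omega_K}[\ell\text{ crosses at some }v]-\sum_v\mu_{\hat{\mathbb C}\setminus K_v}[\ell\text{ crosses at }v].\tag{2.11}
$$

The real angles $\theta^v$ determine a homotopy class for each edge, as follows. Fix $\Gamma_*\in\mathcal N$ that meets each $B_v$ in radial segments, with arguments $(a^j)\in\mathcal T_{n_v}$. From the $j$-th marked point at $v$, follow the ray $t\mapsto f_v(te^{\mathrm i\theta^{v,j}})$ until it reaches $\partial B_v$. On this ray, use the branch of the argument that tends to $\theta^{v,j}$ at infinity. Then turn along $\partial B_v$ until the argument equals $a^j$, follow the edge of $\Gamma_*$, and finish in the same way at its other end.

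Replacing $\theta^v$ by $\theta^v+2\pi k_v$ applies $k_v$ Dehn twists around $K_v$. These twists generate the kernel of the map that collapses the holes [FM12, Proposition 3.19]. Also, homotopic systems of disjoint simple arcs are isotopic. Therefore a configuration is of type $\mathcal N$ exactly when its classes are those given by $\theta+2\pi k$ for some $k\in\mathbb Z^{V^\circ}$.

The class of an edge determines $k_v$ at each of its interior endpoints. Indeed, this can fail only if $\Omega_K$ is an annulus bounded by two holes, and we have excluded that case.

Let $\mathcal Y$ be the space of pairs $(K,\xi)$, where all $K_v$ have radius $r$ and $\xi=(\xi_e)$ is a tuple of simple chords in $(\mathbb H;0,\infty)$. Convergence in $\mathcal Y$ means convergence of the angles, uniform convergence of the $f_v$, and uniform convergence of the chords in the spherical metric.

**Lemma 2.2.** *(a) The curves $\eta_e$ and the numbers $\log H_e$ and $\Lambda$ are continuous on $\mathcal Y$. The map $\mathcal L\colon\mathcal Y\to(-\infty,+\infty]$ is continuous.*

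*(b) Uniformly on $\mathcal Y$, we have $|\Lambda|\le C$, $\mathcal L\ge-C$, and*
$$
\sum_{k\in\mathbb Z^{V^\circ}}\prod_eH_e(\theta+2\pi k)\le C .
$$
*The terms with $\max_v|\theta^{v,1}+2\pi k_v|>L$ sum to at most $\varepsilon_L$, where $\varepsilon_L\to0$ as $L\to\infty$.*

*Proof.* The claims about $\Lambda$ follow from (L1) and (L2), since each $K_v$ has diameter at least $r$. For the same reason, non-contractible loops in $\Omega_K$ have diameter bounded below. Only these loops contribute negatively to (2.1), so $\mathcal L\ge-C$ by (L1).

Let $(K_m,\xi_m)\to(K,\xi)$. Define $\iota_m\colon\Omega_K\to\Omega_{K_m}$ to be $f_{v,m}\circ f_v^{-1}$ where $|z_v|<1/2$ and the identity outside the $B_v$, interpolating in between with a fixed cutoff. For large $m$, this is a diffeomorphism, and its dilatation tends to one. In the boundary coordinates, it is the identity near the boundary.

The normalized lifts of $\iota_m$ to $\mathbb H$ therefore converge to the identity uniformly. By reflection, they converge with their derivatives near $0$ and $\infty$. Consequently $H_{e,m}\to H_e$. Also $\pi_{e,m}\to\pi_e$, uniformly on compact subsets of $\mathbb H$ and near $0$ and $\infty$. This gives $\eta_{e,m}\to\eta_e$.

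Suppose that the $\eta_e$ are simple and disjoint, and enclose them in disjoint tubes $T_e$. For large $m$, each $\xi_{e,m}$ lies in a lift of $\iota_m(T_e)$, so the $\eta_{e,m}$ are simple and disjoint too. Each term of (2.3) is a mass of loops meeting both the chords and the sides of the tubes. These sets converge and stay a positive distance apart. Thus $\mathcal L(\eta_m)\to\mathcal L(\eta)<\infty$ by (L1) and (L2).

Otherwise, two different lifts of the limiting chords meet at a point of $\mathbb H$. Consider the loops in a small evenly covered disk around its projection. By (L2), (L3), and Fatou's lemma, the mass of those with $N\ge2$ tends to infinity. Thus $\mathcal L(\eta_m)\to\infty$, and (a) is proved.

For the sums in (b), we may assume that $\theta^{v,1}\in[0,2\pi]$. The continuity of $H_e$, and likewise that of $H_{\Omega_K}(x_e,y_e)$, uses only locally uniform convergence of the $f_v$. Each depends on at most one angle per hole, so it persists when angles at the same hole coincide. Hence these functions extend continuously to a compact parameter set. By Dini's theorem, the sum of $H_e$ over all classes converges uniformly to the bounded function $H_{\Omega_K}(x_e,y_e)$.

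Different $k$ give different tuples of classes, so the sum in (b) is at most $\prod_eH_{\Omega_K}(x_e,y_e)$. If $|k_v|$ is large, the class of an edge at $v$ lies outside any given finite set. This gives the tail bound. ∎

## 3 Construction of SLE networks

In this section we prove Proposition 1.1 and obtain a formula for $\mathsf P^\kappa$. Let $Q_K$ be the restriction of $Q_{\Omega_K}$ to configurations of type $\mathcal N$, and put
$$
W_K=e^{\frac{\mathfrak c}2\Lambda(K)}\prod_v\mathcal Z(\theta^v)^{-1}\,Q_K .
$$
This measure is nonzero by (2.4). For hulls of radius $r$, Lemma 2.2(b) and the inequalities $\mathfrak c<0$ and $\mathfrak b\ge1$ bound its total mass by
$$
|W_K|\le C(\kappa)\prod_v\mathcal Z(\theta^v)^{-1}.\tag{3.1}
$$
Below, $G$ is a bounded uniformly continuous function of a tuple of curves. It is evaluated on the concatenation of the chords with the arms that precede them.

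**Lemma 3.1.** *Let $K^0$ be marked hulls of radii less than $r$. From each of them, grow an independent multiradial $\mathrm{SLE}_\kappa$ toward $\infty$ until the radius is $r$, and call the result $K$. Then*
$$
Q_{K^0}[G]=\mathrm{const}\cdot\mathsf E\big[W_K[G]\big],
$$
*where the constant does not depend on $G$.*

*Proof.* Fix $v$ and orient the chords at $v$ away from it. They all leave $B_v$, whereas a hull of radius $r$ stays in $\{|z_v|\le4r\}$. Let $\alpha$ be their initial segments at the common time when the radius reaches $r$.

Apply (2.5) to $B_v\setminus K_v^0$, once as a subdomain of $\Omega_{K^0}$ and once as a subdomain of $\hat{\mathbb C}\setminus K^0_v$. A loop meeting $\alpha$ leaves $B_v$ exactly when it crosses at $v$. Hence
$$
\nu_{\Omega_{K^0}}(d\alpha)=e^{\frac{\mathfrak c}2(\Lambda(K^0\cup\alpha)-\Lambda(K^0))}\,\nu_{\hat{\mathbb C}\setminus K_v^0}(d\alpha).
$$
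Inserting this and (2.8) into (2.6) gives
$$
W_{K^0}=\mathrm{const}\cdot\int P(d\alpha)\,W_{K^0\cup\alpha}.
$$
Repeat at the other vertices. ∎

Let $\mathsf E_{\rm st}$ denote expectation over independent stubs of radius $r$ driven by stationary Dyson Brownian motions.

**Lemma 3.2.** *In Lemma 3.1, if the radii of $K^0$ tend to zero, then $\mathsf E[W_K[G]]\to\mathsf E_{\rm st}[W_K[G]]$, uniformly in $K^0$.*

*Proof.* Shift time so that each growth ends at time $0$. By Lemma C, we can couple each driver with a stationary one so that they agree on $[-\tau,0]$, modulo $2\pi$, with probability tending to one. This holds with $\tau\to\infty$ slowly enough. On this event, (2.9) shows that the arms and the maps $f_v$ differ by at most $10re^{-n_v\tau}$, and the final angles agree.

By (2.2),
$$
W_K[G]=\prod_v\mathcal Z(\theta^v)^{-1}\sum_k\prod_eH_e^{\mathfrak b}\int e^{\frac{\mathfrak c}2(\Lambda+\mathcal L)}\,G\,\prod_e\mathrm{SLE}_{\mathbb H}(d\xi_e).
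$$
Each term converges by Lemma 2.2(a) and dominated convergence. The series converges uniformly by Lemma 2.2(b). Thus $W_K[G]$ converges in probability. By Lemma C, the final angles have density at most $C\mathcal Z^4$. So (3.1) is bounded in $L^2$, and the expectations converge. ∎

*Proof of Proposition 1.1.* Lemmas 3.1 and 3.2 show that the normalized measures converge to
$$
\mathsf P^\kappa[G]=\frac{\mathsf E_{\rm st}\big[W_K[G]\big]}{\mathsf E_{\rm st}|W_K|}.\tag{3.2}
$$
The right side does not involve the disks. The approximating measures do not involve $r$ or the coordinates. Hence (3.2) holds for every choice of these.

(a) In (3.2), condition on the stubs and on the chords other than $\eta_e$. Let $\Omega_{e,r}$ be $\Omega_e$ with the stub pieces of $e$ removed. The loop term in (2.4) splits into a part that does not depend on $\eta_e$ or $T_e$, and the part $\mu_{\Omega_{e,r}}[\eta_e;T_e]$. By Lemma A(ii), the conditional law of $\eta_e$ is therefore $\mathrm{SLE}_{\Omega_{e,r}}$. As $r\to0$, the removed slits shrink to the endpoints, and $\mathrm{SLE}_{\Omega_{e,r}}$ converges to $\mathrm{SLE}_{\Omega_e}$. This proves (a).

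(b) Remove the disk $\{|z|\le\varepsilon\}$, with equally spaced marked points, and apply the inversion $z\mapsto\varepsilon/z$. The exterior of $\mathbb D$ becomes a small hole. Multiradial growth from this hole is $n$-radial $\mathrm{SLE}_\kappa$ in the original picture.

By Lemma 3.1, the first $t$ units of this growth have density
$$
\mathsf E\big[\,|W_K|\;\big|\;\text{first }t\text{ units}\big]\big/\,\mathsf E|W_K|
$$
with respect to $n$-radial $\mathrm{SLE}_\kappa$. For fixed $t$, this tends to one uniformly as $\varepsilon\to0$, by Lemma 3.2.

Now stop each curve when it first hits $\{|z|=\delta\}$. This happens before a deterministic common time [AHP26, Lemma 4.1]. For almost every $\delta$, it is a $\mathsf P^\kappa$-almost surely continuous operation. So the stopped curves have the same law under $\mathsf P^\kappa$ and under $n$-radial $\mathrm{SLE}_\kappa$. The latter is transient [AHP26, Theorem 1.2], and letting $\delta\to0$ proves (b). ∎

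## 4 LDP and the geodesic limit

In this section we derive the LDP from (3.2). We use the following two inputs.

**Theorem D.** *(i) ([AHP26, Theorem 3.4].) For fixed starting points and a finite time horizon, $n$-radial $\mathrm{SLE}_\kappa$ satisfies an LDP in the space of disjoint simple curves in the common parameterization, with the uniform metric. The good rate function is $\frac12\int|\dot\theta+2\nabla\mathcal U(\theta)|^2$. The driver $\theta$ is a continuous function of the curves.*

*(ii) ([AP25, Theorem 1.2].) Chordal $\mathrm{SLE}_\kappa$ satisfies an LDP in the space of capacity-parameterized simple chords, with the uniform spherical metric. The good rate function is $I$.*

**Lemma E** (Varadhan's lemma, as in [AHP26, Theorem A.2]). *Let $(P^\kappa)$ satisfy an LDP with good rate function $J$. Let $\Phi^0$ be continuous with values in $[-\infty,\infty)$ and bounded above. Suppose that $\Phi^\kappa=-\infty$ where $\Phi^0=-\infty$, and that elsewhere $|\Phi^\kappa-\Phi^0|\le\delta_\kappa(1+|\Phi^0|)$ with $\delta_\kappa\to0$. Then the measures $e^{\Phi^\kappa/\kappa}P^\kappa$ satisfy both LDP bounds with rate function $J-\Phi^0$, whose sublevel sets are compact.*

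### 4.1 LDP for stubs

We absorb the factor $\mathcal Z(\theta_0)^{-1}$ of $W_K$ into the law of the stub. Fix $L>0$. Let $R^\kappa_L$ be the law under which $\theta_0$ has density proportional to $\mathcal Z^3\,\mathbf 1\{|\theta_0^1|\le L\}$ and $s\mapsto\theta_{-s}$ solves (2.7). We consider pairs $(\theta,\gamma)$ of a regular driver and its stub, with locally uniform convergence of $\theta$ and uniform convergence of $\gamma$.

**Lemma 4.1.** *The laws $R^\kappa_L$ satisfy an LDP on the pairs with $|\theta^1_0|\le L$, with good rate function $E-\min E$.*

*Proof.* **Step 1: the driver.** By Laplace's method, $\theta_0$ satisfies an LDP with good rate function $3(\mathcal U-\min\mathcal U)$. If $\dot\vartheta=-2\nabla\mathcal U(\vartheta)+\dot w$, then
$$
\tfrac d{ds}\mathcal U(\vartheta_s)\le\tfrac18|\dot w_s|^2 .
$$
So there is no collision when $w$ has finite energy. The drift is locally Lipschitz, so the solution map of (2.7) is continuous at every pair of an initial point and a noise of finite energy. Schilder's theorem and the contraction principle [DZ10, Theorem 4.2.1 and the remarks after it] give the LDP for $\theta$, with good rate function $E-\min E$.

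**Step 2: the curves follow the driver.** Let $E(\bar\theta)<\infty$, with stub $\bar\gamma$, and let $\varepsilon,M>0$. We claim that $\bar\theta$ has a neighborhood $O$ such that
$$
\limsup_{\kappa\to0+}\kappa\log R^\kappa_L\big[\theta\in O,\ \|\gamma-\bar\gamma\|>\varepsilon\big]\le-M.\tag{4.1}
$$
Choose $\tau$ with $5e^{-n\tau}\le\varepsilon/8$, and put $\sigma=\tau+1$. Let $O_\delta$ be the set of drivers within $\delta$ of $\bar\theta$ on $[-\sigma,0]$. By (2.10), the event $\|\gamma-\bar\gamma\|>\varepsilon$ implies the event
$$
A=\{\|\gamma^\tau-\bar\gamma^\tau\|>3\varepsilon/4\}.
$$
This event depends only on the driver on $[-\tau,0]$. In turn, $A$ implies $\|\gamma^\sigma-\bar\gamma^\sigma\|\ge\varepsilon/2$.

By Girsanov's theorem and Itô's formula, the density of (2.7) with respect to $\sqrt\kappa B$ on an interval $[s_0,s_1]$ is
$$
\exp\Big(-\tfrac2\kappa\big(\mathcal U(\theta_{s_1})-\mathcal U(\theta_{s_0})\big)-\tfrac1\kappa\int_{s_0}^{s_1}\big(2|\nabla\mathcal U|^2-\kappa\Delta\mathcal U\big)\,ds\Big).
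$$
For small $\delta$, this lies between $e^{-C/\kappa}$ and $e^{C/\kappa}$ on $O_{2\delta}$, with $C$ independent of $\delta$. Brownian motion started from Lebesgue measure is invariant under time reversal. So on $O_\delta$, the law $R^\kappa_L$ is at most $e^{C/\kappa}$ times the law of forward Brownian motion started at time $-\sigma$ from Lebesgue measure.

Now move the starting point to $\bar\theta_{-\sigma}$, by adding a function that is affine on $[-\sigma,-\tau]$ and zero afterwards. This does not affect $A$, it maps $O_\delta$ into $O_{2\delta}$, and its Cameron–Martin density there is at most $e^{C/\kappa}$. Let $P$ be the law of (2.7) started at time $-\sigma$ from $\bar\theta_{-\sigma}$. We obtain
$$
R^\kappa_L[O_\delta\cap A]\le e^{C/\kappa}\,P\big[\theta\in\overline{O_{2\delta}},\ \|\gamma^\sigma-\bar\gamma^\sigma\|\ge\varepsilon/2\big].
$$
The events on the right are closed sets of curves, and they decrease to the empty set as $\delta\to0$. The rate function in Theorem D(i) is good, so its infimum over them tends to infinity. This proves (4.1).

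**Step 3: conclusion.** The lower bound for $(\theta,\gamma)$ follows from Step 1 and (4.1) with $M$ large. This lower bound and (4.1) show that $\gamma$ depends continuously on $\theta$ on each sublevel set of $E$. Hence the sublevel sets of pairs are compact.

For the upper bound, take a closed set disjoint from $\{E-\min E\le M\}$. Each $(\bar\theta,\bar\gamma)$ in this sublevel set has a neighborhood $\{\theta\in O,\ \|\gamma-\bar\gamma\|\le\varepsilon\}$ that misses the closed set, and we may shrink $O$ so that (4.1) holds. Finitely many such open sets $O$ cover the sublevel set. Step 1 bounds the probability that $\theta$ lies in none of them, and (4.1) bounds the rest. ∎

### 4.2 LDP for networks

*Proof of Theorem 1.2 and of the formula in Theorem 1.3.* The stationary driver is reversible and rotation invariant. Therefore, summing over the twists $k$ in (3.2) amounts to giving each $\theta^{v,1}_0$ Lebesgue measure on $\mathbb R$.

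Let $R^\kappa$ be the resulting $\sigma$-finite measure on stubs, normalized so that its restriction to $|\theta^1_0|\le L$ is $2L\,R^\kappa_L$. By (3.2), $\mathsf P^\kappa$ is proportional to the image under concatenation of
$$
M^\kappa=e^{\Phi^\kappa/\kappa}\prod_vR^\kappa(d\theta^v)\prod_e\mathrm{SLE}_{\mathbb H}(d\xi_e),
$$
where
$$
\Phi^\kappa=\tfrac{\kappa\mathfrak c}2(\Lambda+\mathcal L)+\kappa\mathfrak b\sum_e\log H_e .
$$
As $\kappa\to0$, we have $\kappa\mathfrak c/2\to-12$ and $\kappa\mathfrak b\to3$. Put
$$
\Phi^0=-12(\Lambda+\mathcal L)+3\sum_e\log H_e .
$$
Stubs map continuously to marked hulls. By Lemma 2.2, both summands of $\Phi^0$ are continuous and bounded above. Hence the hypotheses of Lemma E on $\Phi^\kappa$ hold.

First restrict to the window $\max_v|\theta^{v,1}_0|\le L$. By Lemma 4.1 and Theorem D(ii), the normalized product measure satisfies an LDP there. Its good rate function is $\sum_vE(\theta^v)+\sum_eI(\xi_e)-c_0$, where $c_0=\sum_v\min E(\theta^v)$. By Lemma E, the restriction of $M^\kappa$ satisfies both LDP bounds with rate function $\mathcal F-c_0$.

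Outside the window, Lemma 2.2(b) and $\mathfrak b\ge1$ give
$$
M^\kappa\big[\max_v|\theta^{v,1}_0|>L\big]\le e^{C/\kappa}\varepsilon_L^{\mathfrak b},\qquad\mathcal F\ge-C-3\log\varepsilon_L .
$$
Letting $L\to\infty$, we see that $M^\kappa$ satisfies both bounds on the whole space, and that $\mathcal F$ has compact sublevel sets.

The minimum of $\mathcal F$ is finite. Indeed, take constant equally spaced drivers, and let each $\eta_e$ be the hyperbolic geodesic of a tube, the tubes being disjoint. Then $\xi_e$ is the geodesic of a subdomain that agrees with $\mathbb H$ near $0$ and $\infty$. It has finite energy by the restriction formula for the Loewner energy [PW24, Section 3].

Applying the two bounds to the whole space gives $\kappa\log|M^\kappa|\to c_0-\min\mathcal F$. So $M^\kappa/|M^\kappa|$ satisfies an LDP with good rate function $\mathcal F-\min\mathcal F$.

The open set $\{\mathcal L<\infty\}$ has full measure and contains all points of finite rate, so the LDP holds on it. On this set, concatenation is a continuous map to $\mathcal N$. The contraction principle now gives Theorem 1.2 with the stated rate function. ∎

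### 4.3 The Loewner energy of a network

*Proof of (1.3).* Let $\varphi\colon\mathbb H\to\Omega_e$ be conformal and send $0,\infty$ to the ends of $e$. We can choose it continuously in $\Gamma\setminus e$. Locally, require $|\varphi^{-1}(p)|=1$ for a fixed point $p$, and then average the logarithms of the scale factors with a partition of unity. The continuity holds in the uniform norm, because the boundaries are uniformly locally connected along convergent sequences [Pom92, Corollary 2.4].

By Proposition 1.1(a), $\mathsf P^\kappa$ is the image of the law of $\Gamma\setminus e$ and an independent $\mathrm{SLE}_{\mathbb H}$ under the continuous injection
$$
(\Gamma\setminus e,\xi)\mapsto(\Gamma\setminus e)\cup\varphi(\xi).
$$
By contraction, $\Gamma\setminus e$ satisfies an LDP with some good rate function $\mathcal I_e$. A second contraction and the uniqueness of rate functions give (1.3). ∎

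From now on, we assume that all edges are dividing. By (1.3), every zero of $\mathcal I$ has geodesic edges.

**Lemma 4.2.** *If $\mathcal I(\Gamma)<\infty$ and all edges of $\Gamma$ are geodesic, then the edges have tangents at each interior vertex.*

*Proof.* Let $v$ have degree $n$. Take a corner of a face at $v$, and map that face onto $\mathbb H$ by a conformal map $y$ sending the corner to $\infty$. The edges are geodesic, so $y$ continues across each edge at $v$ and maps the next face onto the opposite half-plane. After a full turn, $y$ becomes $py+q$, where $p,q$ are real and $p$ has the sign of $(-1)^n$.

If $p\ne1$, translate $y$ so that $q=0$, and put
$$
w=\exp\Big(\frac{2\pi\mathrm i\,\log y}{\log|p|-\mathrm i\pi n}\Big).
$$
If $p=1$, then $n$ is even, and we define $w\sim y^{-2/n}$ by solving $y=w^{-n/2}+\frac q{2\pi\mathrm i}\log w$ for large $|y|$. In both cases, $w$ is single-valued, tends to zero at $v$, and has winding number one. So it is a local coordinate at $v$. If $|p|=1$, then $y\sim w^{-n/2}$, and the edges have tangents. If $|p|\ne1$, the edges are logarithmic spirals in the coordinate $w$.

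It remains to exclude spirals. The stub at $v$ has a driver with $E(\theta)<\infty$. By [AHP24, Proposition 4.7], applied to the time reversal, $\theta_s$ becomes equally spaced as $s\to-\infty$. Thus $\nabla\mathcal U(\theta_s)\to0$. By (1.1), $\theta_{s+u}-\theta_s\to0$ locally uniformly in $u$.

After rescaling and rotation, the hull at time $s$ therefore converges in the Carathéodory sense to a straight regular star. If $|p|\neq1$, every such limit would instead be a union of initial arcs of logarithmic spirals. Hence $|p|=1$. ∎

**Lemma 4.3.** *At most one network in $\mathcal N$ has geodesic edges with tangents at the interior vertices.*

*Proof.* Let $\Gamma_0$ and $\Gamma_1$ be two such networks, and lift them to the universal cover $\tilde X$ of $X\setminus V$. The *sides* of a lifted face are lifted edges and lifted components of $\partial X\setminus V$. The isotopy identifies the faces and sides of the two lifts.

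For each lifted face $F$, let $\Delta_F$ be the simplex of probability vectors on its sides, with the supremum norm. If two faces share a side $e$, glue their simplices at the point masses $\delta_e$. This gives a tree of simplices $\mathcal S$, which we equip with the path metric.

For $z$ in the face $F$ of $\Gamma_i$, let $u_i(z)\in\Delta_F$ be the vector of harmonic measures $\omega_e(z)$ of the sides of $F$. Setting $u_i=\delta_e$ on $e$, we get a continuous map $u_i\colon\tilde X\to\mathcal S$.

For a lifted edge $e$ with a chosen positive side, let $s_e$ be the signed distance from $\delta_e$ in $\mathcal S$. In the two adjacent faces, $s_e\circ u_i=\pm(1-\omega_e)$. This is harmonic across $e$, because $e$ is geodesic.

In any face $F$ on the positive side, $s_e\circ u_i=m+1-\omega_{e'}$, where $e'$ is the side of $F$ nearest to $e$ and $m\ge0$ is an integer. Let $e''\ne e'$ be a lifted edge bounding $F$, with $F$ on its negative side. Since $\omega_{e'}+\omega_{e''}\le1$, near $e''$ we have
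$$
s_e\circ u_i\ge m+1+s_{e''}\circ u_i ,
$$
with equality on and beyond $e''$. The inequality is strict in $F$ if $F$ has at least three sides, and then $s_e\circ u_i$ is not harmonic across $e''$. In all cases, $s_e\circ u_i$ is subharmonic where it exceeds $-1$. By symmetry, it is superharmonic where it is less than $1$.

Put $D=\operatorname{dist}(u_0,u_1)$. For every $e$,
$$
D\ge s_e\circ u_0-s_e\circ u_1 .\tag{4.2}
$$
If $z$ lies in the same open face for both networks, then $D$ is a maximum of harmonic functions near $z$. Otherwise, some $e$ satisfies $s_e(u_0(z))\ge0\ge s_e(u_1(z))$. Then (4.2) is an equality at $z$, and its right side is subharmonic near $z$. Hence $D$ is subharmonic.

The function $D$ descends to $X\setminus V$ and vanishes on $\partial X\setminus V$. It is bounded near boundary vertices, where only two corners meet. It is bounded near interior vertices too, because the edges of both networks have bounded argument there. So $D$ equals a constant $\delta$, and $\delta=0$ if $\partial X\ne\emptyset$.

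Suppose that $X$ is closed and $\delta>0$. By Euler's formula and our exclusion, some face $F$ has at least three sides. Take $z$ in the face $F$ of $\Gamma_0$. Possibly after exchanging $\Gamma_0$ and $\Gamma_1$, equality holds in (4.2) at $z$ for a side $e$ of $F$ that has $F$ on its positive side.

Let $O$ be the component of $\{-1<s_e\circ u_0<1+\delta\}$ containing $z$. The set where equality holds in (4.2) is closed in $O$. It is also open: at such a point $s_e\circ u_1<1$, so the maximum principle applies. Therefore $s_e\circ u_0=\delta+s_e\circ u_1$ is both subharmonic and superharmonic on $O$. But $O$ contains $F$ and its other sides, across which $s_e\circ u_0$ is not harmonic. This contradiction gives $u_0=u_1$, and so $\Gamma_0=\Gamma_1$. ∎

*Proof of Theorem 1.4.* Since $\mathcal I$ is good and has infimum zero, it has a zero. By (1.3) and Lemma 4.2, every zero has geodesic edges with tangents at the interior vertices. By Lemma 4.3, there is only one such network. By goodness, $\mathcal I$ has a positive infimum outside any neighborhood of it, and the upper bound in Theorem 1.2 gives the last claim. ∎
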